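\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\title{The bubble diagram of self-avoiding walks diverges\\ in three and four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\x{x_{\rm c}}
\def\e{{\rm e}}
\def\ii{{\rm i}}
\def\Z{\mathbb{Z}}
\def\SAW{{\rm SAW}}
\def\bub{\mathsf{B}}
\def\W{\mathsf{W}}
\def\X{\mathsf{X}}
\def\la{\langle}
\def\ra{\rangle}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
Hara and Slade proved in 1992 that the critical two-point function of self-avoiding walks on $\Z^d$ is square-summable when $d\geq5$. This property, the bubble condition, is the standard criterion for mean-field behaviour, and it has long been expected to fail for $d=3$ and $d=4$. We prove that it does. The proof resembles the stickbreak argument used to determine the critical surface fugacities of the honeycomb lattice. If the bubble were finite, a walk could be broken and reflected at so many places that its mean-square displacement would be at most $n(\log n)^{o(1)}$, which forces an infinite bubble when $d\leq4$. In an appendix we combine the parafermionic identity with recently announced bridge estimates to obtain $c_n\geq c\,n^{1/16}\mu^n$ for the number of walks on the honeycomb lattice.
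\end{abstract}

\section{Introduction}\label{sec:intro}

A self-avoiding walk (SAW) is a lattice path which visits no vertex twice. It is the basic lattice model of a polymer in a good solvent, and we refer to~\cite{MS} for general background. Let $c_n(v)$ be the number of $n$-step nearest-neighbour SAWs on $\Z^d$ from the origin to $v$, and let $c_n=\sum_v c_n(v)$. Since $c_{n+m}\leq c_nc_m$, the growth constant
\[\mu:=\lim_{n\to\infty}c_n^{1/n}\]
exists, and $c_n\geq\mu^n$. With $\x=\mu^{-1}$, the \emph{critical two-point function} and the \emph{bubble diagram} are
\[G(v):=\sum_{n\geq0}c_n(v)\,\x^n\qquad\text{and}\qquad\bub:=\sum_{v\in\Z^d}G(v)^2.\]

For simple random walk, the analogue of $\bub$ is the expected number of intersections of two independent walks, which is finite exactly when $d\geq5$. For SAWs, the \emph{bubble condition} $\bub<\infty$ implies that $\sum_nc_nx^n$ diverges like a simple pole at $\x$, as it does for random walk (see~\cite{BFF} and~\cite[Section 1.5]{MS}). Hara and Slade~\cite{HS} verified the condition for all $d\geq5$, using the lace expansion of Brydges and Spencer~\cite{BS}. Its failure for $d\leq4$ is one of the usual ways to formulate the prediction that the upper critical dimension is four.

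Much less is known in this direction. The Simon--Lieb inequality shows that the sum of $G$ over the boundary of a cube centred at the origin is bounded away from zero (see~\cite{MS}). This gives $\bub\geq c\sum_r r^{1-d}$, which settles $d=2$ but not $d=3$ or $d=4$. For the continuous-time \emph{weakly} self-avoiding walk on $\Z^4$ with small repulsion, divergence follows from the renormalisation group analysis of Bauerschmidt, Brydges and Slade~\cite{BBS}. For the Ising and $\varphi^4$ models in $d=3,4$, it was proved by Duminil-Copin and Panis~\cite{DP}. They use random currents and reflection positivity, neither of which is available for SAWs. Our main result is the following.

\begin{thm}\label{thm:main}
For nearest-neighbour self-avoiding walks on $\Z^3$ and on $\Z^4$,
\[\bub=\infty.\]
Consequently, the bubble condition holds on $\Z^d$ if and only if $d\geq5$.
\end{thm}

One expects $G(v)$ to decay like $|v|^{-(d-2+\eta)}$, and the Simon--Lieb bound corresponds to $\eta\leq1$. Theorem~\ref{thm:main} immediately improves this, and in four dimensions it reaches the predicted value $\eta=0$.

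\begin{cor}\label{cor:eta}
If $G(v)\leq C|v|^{-(d-2+\eta)}$ for all $v\neq0$, then $\eta\leq1/2$ when $d=3$, and $\eta\leq0$ when $d=4$.
\end{cor}

The plan of the proof resembles part of Beaton's computation of the critical surface fugacity on the rotated honeycomb lattice~\cite{Beaton}. That result rests on showing that irreducible bridges have infinite mean height. One supposes the mean is finite, shows that there is then a positive density of points at which a walk can be broken and one piece moved rigidly, and obtains a contradiction by examining the width of the walk. This \emph{stickbreak} argument is due to Duminil-Copin and Hammond~\cite{DH}, and was first applied to adsorption in~\cite{BBDDG}. The version in~\cite{Beaton} also uses reflections of the later pieces of a walk to show that a mean horizontal displacement vanishes.

Here the finite quantity is $\bub$, and reflections are used to cancel correlations between displacements. We have no renewal points, so a broken walk can collide with itself. Short-range collisions are repaired by a local surgery, and long-range ones are controlled by the bubble. The conclusion is that the mean-square displacement is at most $n(\log n)^{o(1)}$, and a walk this compact has an infinite bubble if $d\leq4$. The assumption is essential for this bound: without it, the best estimate for the displacement on $\Z^3$ and $\Z^4$ in the literature is only slightly better than $o(n)$~\cite{DH,APPP}.

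Section~\ref{sec:bounds} collects the first consequences of the bubble condition, Section~\ref{sec:broken} constructs the stickbreak operation, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. The only outside results needed for the divergence are Kesten's pattern theorem and a classical maximal inequality.

\subsection{The number of walks}

It is further expected that $c_n/\mu^n\to\infty$ when $2\leq d\leq4$. Theorem~\ref{thm:main} is a necessary condition for this (see Lemma~\ref{lem:A}), but we do not prove it on $\Z^d$. On the honeycomb lattice, where Nienhuis~\cite{Nienhuis} predicted that $c_n/\mu^n$ grows like $n^{11/32}$, the other ingredient of~\cite{Beaton} is available, namely the parafermionic identity of Duminil-Copin and Smirnov~\cite{DS}. In the appendix we use it to improve the bound $c_n\geq\mu^n$ by a power of $n$.

\begin{thm}\label{thm:hex}
Assume the honeycomb bridge estimates $({\rm H}_1)$ and $({\rm H}_2)$ of~\cite{OAI}, which are stated in the appendix. Then there is $c>0$ such that the number of $n$-step SAWs on the honeycomb lattice satisfies
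\[c_n\geq c\,n^{1/16}\big(2+\sqrt2\big)^{n/2}\qquad\text{for all }n\geq1.\]
\end{thm}

The two estimates come from a recent preprint, and we quote them without reproving them. They play no part in Theorem~\ref{thm:main}.

\section{The basic bounds}\label{sec:bounds}

\emph{Throughout Sections~\ref{sec:bounds}--\ref{sec:proof} we assume that $d\geq2$ and $\bub<\infty$.} The letters $C$ and $c$ denote positive constants which depend only on $d$ and may change from line to line.

We identify walks which differ by a translation, so that a walk $\gamma=(\gamma_0,\ldots,\gamma_n)$ is determined by its sequence of steps. Its length is $|\gamma|=n$, and $\gamma_J$ is its restriction to a time interval $J$. Its displacement is $\Delta(\gamma)=\gamma_n-\gamma_0$, the first coordinate of $\Delta(\gamma)$ is $\X(\gamma)$, and its \emph{width} is
\[\W(\gamma):=\max_{0\leq s\leq t\leq n}|\X(\gamma_{[s,t]})|.\]

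Let $\SAW_n$ be the set of $n$-step SAWs. For a function $f$ on this set, define
\[\la f\ra_n:=\x^n\sum_{\gamma\in\SAW_n}f(\gamma).\]
We write $\la f;E\ra_n$ when the sum is restricted to an event $E$, and call $\la E\ra_n:=\la1;E\ra_n$ the \emph{weight} of $E$. Put $a_n:=\la1\ra_n\geq1$ and $p_n(v):=c_n(v)\x^n$. If $\gamma$ is cut into consecutive pieces $\omega_1,\ldots,\omega_r$ of prescribed lengths $n_1,\ldots,n_r$, then each piece is self-avoiding. Hence, for non-negative functions $f_i$,
\begin{equation}\label{eqn:cut}
\big\la f_1(\omega_1)\cdots f_r(\omega_r)\big\ra_n\leq\la f_1\ra_{n_1}\cdots\la f_r\ra_{n_r}.
\end{equation}

\subsection{Counting walks}

The first lemma shows that each unconstrained piece in~\eqref{eqn:cut} costs only a constant. Its proof uses the standard differential inequality of~\cite{BFF,MS}.

\begin{lem}\label{lem:A}
For all $n$ we have $a_n\leq A:=\e^2\bub^2$.
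\end{lem}
\begin{proof}
Let $\chi(x)=\sum_nc_nx^n$ for $0<x<\x$. Given two SAWs from the origin, cut both at the last vertex $v$ of the first which lies on the second. The two initial pieces run from $0$ to $v$. The two final pieces meet only at $v$, so together they form a SAW with a marked vertex. Therefore
\[\chi(x)^2\leq\bub\sum_{n\geq0}(n+1)c_nx^n=\bub\,\big(x\chi(x)\big)'.\]
This says that $-(1/(x\chi))'\geq1/(\bub x^2)$, and integrating up to $\x$ gives $\chi(x)\leq\bub/(1-x/\x)$.

For $n\geq1$, taking $x=\x n/(n+1)$ yields $a_0+\cdots+a_n\leq\e\bub(n+1)$. Finally, $\sqrt{a_n}\leq\sqrt{a_ia_{n-i}}\leq(a_i+a_{n-i})/2$, and we average over $0\leq i\leq n$. The case $n=0$ is trivial.
\end{proof}

The next quantity measures how easily a walk of length about $2^k$ can end at a given point. For $k\geq4$, let
\[q_k:=2^k\max_{v\in\Z^d}\sum_{2^{k-2}\leq m<2^{k+1}}p_m(v).\]

\begin{lem}\label{lem:q}
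We have $\sum_{k\geq4}q_k\leq40\bub$.
\end{lem}
\begin{proof}
Let $H_k=\sum_{2^{k-4}\leq m<2^{k+1}}p_m$. Each $m$ in the definition of $q_k$ can be written in at least $2^{k-3}$ ways as $m_1+m_2$ with $m_1,m_2\geq2^{k-4}$, and for each of these $p_m\leq p_{m_1}*p_{m_2}$. By the Cauchy--Schwarz inequality,
\[q_k\leq8\max_v\,(H_k*H_k)(v)\leq8\sum_vH_k(v)^2\leq8\sum_vH_k(v)G(v).\]
The lemma follows because $\sum_kH_k\leq5G$.
\end{proof}

\subsection{The width of a walk}

Our eventual aim is to bound the growth of
\[L(n):=\max_{1\leq m\leq n}\frac{\la\X^2\ra_m}{m}.\]
We first note that $L$ controls the width as well as the endpoint, and that it suffices to consider dyadic lengths.

\begin{lem}\label{lem:width}
For all $n\geq1$ and $k\geq0$,
\begin{align}
\la\W^2\ra_n&\leq CnL(n),\label{eqn:width}\\
L(2^{k+1})&\leq C\max_{0\leq j\leq k}2^{-j}\la\X^2\ra_{2^j}\leq CL(2^k).\label{eqn:dyadic}
\end{align}
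\end{lem}
\begin{proof}
We use the following case of~\cite[Theorem 10.1]{Billingsley}. Let $S_0=0,S_1,\ldots,S_n$ be random variables and put $M_{rst}=\min\{|S_s-S_r|,|S_t-S_s|\}$ for $r\leq s\leq t$. Suppose that $\mathbb P(M_{rst}\geq\lambda)\leq\lambda^{-4}u^2(t-r)^2$ for all such $r,s,t$ and all $\lambda>0$. Then $M=\max M_{rst}$ satisfies $\mathbb P(M\geq\lambda)\leq C\lambda^{-4}u^2n^2$, with a universal constant $C$.

Take $\mathbb P$ to be the uniform measure on $\SAW_n$, and $S_t=\X(\gamma_{[0,t]})$. Since $a_n\geq1$, inequality~\eqref{eqn:cut} gives
\[\mathbb E\big[(S_s-S_r)^2(S_t-S_s)^2\big]\leq A^2L(n)^2(s-r)(t-s).\]
So the hypothesis holds with $u=AL(n)$, and integrating the tail bound gives $\mathbb E M^2\leq CnL(n)$. As $\W\leq2(M+|S_n|)$ and $a_n\leq A$, we obtain~\eqref{eqn:width}.

For~\eqref{eqn:dyadic}, write $m\leq2^{k+1}$ as a sum of powers $2^j$ with $j\leq k$, none used more than twice, and cut the walk accordingly. By Minkowski's inequality and~\eqref{eqn:cut},
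\[\la\X^2\ra_m^{1/2}\leq2A\sum_{j\leq k:\,2^j\leq m}\la\X^2\ra_{2^j}^{1/2}\leq C\sqrt m\,\max_{j\leq k}\big(2^{-j}\la\X^2\ra_{2^j}\big)^{1/2}.\qedhere\]
\end{proof}

\section{Broken self-avoiding walks}\label{sec:broken}

Let $\rho$ be the reflection of $\Z^d$ which changes the sign of the first coordinate. For $\gamma\in\SAW_n$ and $0\leq\tau\leq n$, let $\gamma^\tau$ be the walk obtained by keeping the first $\tau$ steps and applying $\rho$ to all the others. This is one of the moves of the pivot algorithm~\cite{MSokal}, and the result need not be self-avoiding. We treat its long-range and short-range collisions separately.

\subsection{Long-range collisions}

For integers $r\geq0$ and $k\geq4$, say that the time $\tau$ is \emph{$(r,k)$-blocked} if there are times $0\leq s\leq\tau\leq u\leq n$ with
\[2^k\leq\max\{\tau-s,\,u-\tau\}<2^{k+1}\qquad\text{and}\qquad|\gamma^\tau_u-\gamma^\tau_s|_1\leq r.\]
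We need to know that this is rare, even when walks are weighted by their squared width near $\tau$.

\begin{lem}\label{lem:blocked}
Let $\ell\geq1$, and let $J\subset[0,n]$ be an interval of length at most $\ell$ which contains $\tau$. Then
\begin{align}
\big\la\tau\text{ is $(r,k)$-blocked}\big\ra_n&\leq C(r+1)^dq_k,\label{eqn:blocked}\\
\big\la\W(\gamma_J)^2;\ \tau\text{ is $(r,k)$-blocked}\big\ra_n&\leq C(r+1)^dq_k\,\ell L(\ell).\label{eqn:blockedW}
\end{align}
\end{lem}
\begin{proof}
We treat the case $u-\tau\geq\tau-s$. The other case is the same with the two sides of $\tau$ exchanged.

There are at least $2^{k-1}$ times $t$ such that $t-\tau$ and $u-t$ are both at least $2^{k-2}$. Cutting $\gamma$ at $s,\tau,t,u$ gives five pieces $\omega_1,\ldots,\omega_5$, possibly empty, which satisfy
\begin{equation}\label{eqn:five}
|\omega_2|<2^{k+1},\qquad2^{k-2}\leq|\omega_3|,|\omega_4|<2^{k+1},\qquad\big|\Delta(\omega_2)+\rho\Delta(\omega_3)+\rho\Delta(\omega_4)\big|_1\leq r.
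\end{equation}
We bound the indicator of our event by $2^{1-k}$ times the number of triples $(s,t,u)$ for which~\eqref{eqn:five} holds, and we drop the mutual avoidance of the pieces.

First sum over $\omega_1$ and $\omega_5$. Their lengths are determined by the other pieces, so they contribute at most $A^2$. Next sum over $\omega_3$, including its length. Given $\omega_2$ and $\omega_4$, its displacement has at most $(2r+1)^d$ possible values, so it contributes at most $(2r+1)^d2^{-k}q_k$. Finally, each of $\omega_2$ and $\omega_4$ contributes at most $2^{k+1}A$. Multiplying these factors by $2^{1-k}$ gives~\eqref{eqn:blocked}. Note that the roles of $\omega_3$ and $\omega_4$ could have been exchanged.

For~\eqref{eqn:blockedW}, let $W_i$ be the width of the last $\min\{\ell,|\omega_i|\}$ steps of $\omega_i$ if $i\leq2$, and of the first $\min\{\ell,|\omega_i|\}$ steps if $i\geq3$. Because $J$ is an interval containing $\tau$,
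\[\W(\gamma_J)^2\leq(W_1+\cdots+W_5)^2\leq5(W_1^2+\cdots+W_5^2).\]
Each $W_i$ is a function of $\omega_i$ alone. By~\eqref{eqn:cut} and~\eqref{eqn:width}, it satisfies $\la W_i^2\ra_m\leq C\ell L(\ell)$ for every length $m$. For the term $W_i^2$ we repeat the summation above, exchanging the roles of $\omega_3$ and $\omega_4$ if $i=3$. The only change is that one factor $A$ becomes $C\ell L(\ell)$.
\end{proof}

\subsection{Short-range collisions}

A short loop created by the reflection can be erased, but we then need to restore the length of the walk. For this we use a pair of patterns whose lengths differ by two, a device from Kesten's ratio limit theorem~\cite{Kesten}.

Let $\pi_0,\ldots,\pi_N$ be a Hamiltonian path of $\{0,\ldots,4\}^{d-1}$ which starts at a corner and sweeps, one after another, the lines in a fixed coordinate direction. Here $N=5^{d-1}-1$ is even. The line through the centre contains three consecutive interior points, so there is an $i$ for which $\pi_{2i}$ and $\pi_{2i+1}$ are both interior. Let $V$ be the walk
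\[(0,\pi_0),(1,\pi_0),(1,\pi_1),(0,\pi_1),(0,\pi_2),\ldots,(0,\pi_N),(1,\pi_N),\ (2,\pi_N),(2,\pi_{N-1}),\ldots,(2,\pi_0),\]
which fills the box $\{0,1,2\}\times\{0,\ldots,4\}^{d-1}$. Let $U$ be the walk obtained by omitting $(1,\pi_{2i})$ and $(1,\pi_{2i+1})$.

Apart from each other, all neighbours of the two omitted vertices are vertices of $U$ other than its endpoints. A SAW containing $U$ therefore cannot visit them. It follows that in any SAW an occurrence of $U$ can be replaced by $V$, giving a SAW which is two steps longer.

Any number of copies of $U$ can be joined into a SAW by steps in the first coordinate direction. For such a pattern, Kesten's pattern theorem (\cite{Kesten}, see also~\cite[Theorem 7.2.3]{MS}) says that the SAWs on which it does not occur have exponential growth rate strictly less than $\mu$. In particular,
\begin{equation}\label{eqn:pattern}
\la U\text{ does not occur}\ra_m\to0\qquad\text{as }m\to\infty.
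\end{equation}

Given integers $g\geq R$, call $w,w'\in\SAW_{2g}$ \emph{partners} if their first $g-R$ steps agree and the last $g-R$ steps of $w'$ are the images under $\rho$ of those of $w$. This relation is symmetric. Writing $\deg(w)$ for the number of partners of $w$, we have
\begin{equation}\label{eqn:deg}
\deg(\rho w)=\deg(w)\leq D:=(2d)^{2R}.
\end{equation}

\begin{lem}\label{lem:partner}
Let $\varepsilon=(4A)^{-2}$. There is an integer $R\geq16$ such that
\[\la\deg(w)=0\ra_{2g}\leq\varepsilon\qquad\text{for all }g\geq R.\]
\end{lem}
\begin{proof}
By~\eqref{eqn:blocked} and Lemma~\ref{lem:q}, we can choose $k_0\geq4$, independently of $g$, so that the walks $w\in\SAW_{2g}$ for which the time $g$ is $(0,k)$-blocked for some $k\geq k_0$ have weight at most $\varepsilon/2$. Let $h=2^{k_0}$. By~\eqref{eqn:pattern}, we can choose $m$ with $hA^2\la U\text{ does not occur}\ra_m\leq\varepsilon/2$. Set $R=h(m+1)$.

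Divide $[g-R,g-h]$ into $h$ intervals of length $m$. By~\eqref{eqn:cut}, the walks for which one of these intervals contains no occurrence of $U$ have weight at most $\varepsilon/2$. We show that every $w$ outside these two exceptional sets has a partner.

Let $s\leq g$ be the first time at which $w^g$ visits a vertex of $w^g_{[g,2g]}$, and let $u\geq g$ satisfy $w^g_u=w^g_s$. Then $g-s<h$ and $u-g<h$, and $u-s$ is even because $\Z^d$ is bipartite. Deleting the steps between times $s$ and $u$ leaves a SAW which still has $h$ occurrences of $U$ in $[g-R,g-h]$, no two sharing a step. Replace $(u-s)/2$ of them by $V$, one at a time. The result is a SAW of length $2g$ whose first and last $g-R$ steps are those of $w^g$, so it is a partner of $w$.
\end{proof}

From now on $R$, and hence $D$, is fixed.

\subsection{The stickbreak operation}

Let $g\geq R$ be a power of two. Fix an interval $J\subset[0,n]$ of length $\ell$, and inside it $m\geq1$ consecutive intervals of length $2g$, which we call \emph{cells}. A \emph{stickbreak} of $\gamma\in\SAW_n$ consists of choosing a cell $I$, replacing $\gamma_I$ by one of its partners, and applying $\rho$ to every step after $I$. The next proposition says that this operation is nearly a symmetry of $\la\cdot\ra_n$.

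\begin{prop}\label{prop:stickbreak}
Let $f$ be a function on $\SAW_n$ with $|f(\gamma)|\leq\W(\gamma_J)^2$. Suppose that $f(\gamma')=-f(\gamma)$ whenever $\gamma'\in\SAW_n$ is obtained from $\gamma\in\SAW_n$ by a stickbreak. Then
\[|\la f\ra_n|\leq C\ell L(\ell)\bigg(\frac1m+\sum_{k:\,g\leq2^k\leq n}q_k\bigg).\]
\end{prop}
\begin{proof}
Let $Z(\gamma)=\sum_I\deg(\gamma_I)$ be the number of stickbreaks of $\gamma$. Call a stickbreak \emph{successful} if its result $\gamma'$ is self-avoiding. In that case $|Z(\gamma')-Z(\gamma)|\leq D$, by~\eqref{eqn:deg}. Define
\[\theta(\gamma):=\sum\frac1{\max\{Z(\gamma),Z(\gamma')\}}\in[0,1],\]
where the sum is over the successful stickbreaks of $\gamma$. Each of these is undone by exactly one stickbreak of $\gamma'$ in the same cell. This involution preserves the summand and changes the sign of $f$. Thus $\la f\theta\ra_n=0$, and
\begin{equation}\label{eqn:theta}
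|\la f\ra_n|\leq\big\la\W(\gamma_J)^2(1-\theta)\big\ra_n.
\end{equation}

Suppose that a stickbreak in the cell with midpoint $\tau$ fails, so that $\gamma'_s=\gamma'_u$ for some $s<u$. The steps of $\gamma'$ and $\gamma^\tau$ differ only in $[\tau-R,\tau+R]$. It follows that $|\gamma^\tau_u-\gamma^\tau_s|_1\leq4R$. It also follows that $\gamma'_{[0,\tau-R]}$ and $\gamma'_{[\tau+R,n]}$ are self-avoiding, so $u>\tau-R$ and $s<\tau+R$. Since the partner is self-avoiding, we must have $s<\tau-g$ or $u>\tau+g$. Replacing $s$ by $\min\{s,\tau\}$ and $u$ by $\max\{u,\tau\}$ moves at most one of them, by less than $R$. So $\tau$ is $(5R,k)$-blocked for some $k$ with $g\leq2^k\leq n$.

Let $F(\gamma)$ be the number of cells whose midpoints are blocked in this way. At most $DF$ stickbreaks fail, so $\theta\geq(Z-DF)/(Z+D)$. On the event $Z\geq m/2$ this gives $1-\theta\leq2D(F+1)/m$. By~\eqref{eqn:cut}, \eqref{eqn:width} and~\eqref{eqn:blockedW}, the contribution of this event to~\eqref{eqn:theta} satisfies the required bound.

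If $Z<m/2$, then more than $m/2$ cells have degree zero, and there are at most $2^m$ choices for the set of such cells. Cut $\gamma$ into the $m$ cells and the two outer pieces. Then $\W(\gamma_J)^2$ is at most $m+2$ times the sum of the squared widths of the parts of these pieces lying in $J$. In each term of this sum, one piece contributes at most $C\ell L(\ell)$ to~\eqref{eqn:cut}. By Lemma~\ref{lem:partner}, at least $m/2-1$ others contribute at most $\varepsilon$ each, and the rest contribute at most $A$ each. Hence
\[\big\la\W(\gamma_J)^2;\,Z<m/2\big\ra_n\leq C\ell L(\ell)\,(m+2)^2\,2^mA^{m+1}\varepsilon^{m/2-1}\leq C\ell L(\ell)\,(m+2)^22^{-m},\]
which is at most $C\ell L(\ell)/m$.
\end{proof}

\section{Proof of the divergence of the bubble diagram}\label{sec:proof}

We begin by identifying the bound on the displacement which is needed.

\begin{prop}\label{prop:reduction}
If $L(2^k)\leq\sqrt k$ for all large $k$, then $d\geq5$.
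\end{prop}
\begin{proof}
Let $\Lambda_k$ be the set of $v\in\Z^d$ with $|v|_2^2\leq2d\,2^kL(2^k)$. For $m\leq2^k$, symmetry gives $\la|\Delta|_2^2\ra_m=d\la\X^2\ra_m\leq d\,2^kL(2^k)$. By Markov's inequality,
\[\sum_{v\in\Lambda_k}p_m(v)\geq a_m-\tfrac12\geq\tfrac12.\]
So for $k\geq1$, the function $G_k=\sum_{2^{k-1}<m\leq2^k}p_m$ has sum at least $2^{k-2}$ over $\Lambda_k$. Since $G\geq\sum_kG_k$, the Cauchy--Schwarz inequality gives
\[\bub\geq\sum_{k\geq1}\sum_vG_k(v)^2\geq\sum_{k\geq1}\frac{4^{k-2}}{|\Lambda_k|}\geq c\sum_{k\geq1}\frac{2^{(2-d/2)k}}{L(2^k)^{d/2}}.\]
If $d\leq4$, the $k$th term of the last sum is at least $1/k$ for large $k$. This contradicts $\bub<\infty$.
\end{proof}

In four dimensions we therefore cannot afford to lose a constant factor each time the length doubles, as a direct use of~\eqref{eqn:cut} would. Instead we compare consecutive scales within a single walk, and apply~\eqref{eqn:cut} only to their difference.

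If $2^k$ divides $|\gamma|$, cut $\gamma$ into blocks of length $2^k$, and let $Q_k(\gamma)$ be the sum of $\X^2$ over these blocks. Put $b_k=\lceil2\log_2k\rceil$, and fix $k_1\geq2$ so that $2^{k-3b_k-1}\geq R$ for all $k\geq k_1$. For such $k$, define
\[\delta_k:=2^{-b_k}+\sum_{j:\,|j-k|\leq3b_k+1}q_j.\]

\begin{prop}\label{prop:scales}
For $k_1\leq k<K$,
\[\la Q_{k+1}-Q_k\ra_{2^K}\leq C\,2^KL(2^k)\,\delta_k.\]
\end{prop}
\begin{proof}
Write $b=b_k$ and $\sigma=2^kL(2^k)$. We first work with walks of length $n=2^{k+1}M$, where $1\leq M\leq2^{2b}$. Divide $[0,n]$ into intervals $J_1,\ldots,J_M$ of length $2^{k+1}$. Divide each $J_i$ into three parts: its first half, the next $2^{k-2b}$ steps, and the remainder. Let $Y_i$, $Y_i^\circ$ and $Y_i'$ be the values of $\X$ on these parts, and set
\[\xi_i=Y_iY_i',\qquad S=\xi_1+\cdots+\xi_M.\]
Then
\begin{equation}\label{eqn:Qdiff}
Q_{k+1}-Q_k=2S+2\sum_{i=1}^MY_iY_i^\circ.
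\end{equation}
By~\eqref{eqn:cut} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn:moments}
\la\xi_i^2\ra_n\leq A^3\sigma^2\qquad\text{and}\qquad\la|Y_iY_i^\circ|\ra_n\leq A^22^{-b}\sigma.
\end{equation}

Fix $i$, and split the middle part of $J_i$ into $m=2^b$ cells of length $2g$, where $g=2^{k-3b-1}$. A stickbreak in one of these cells preserves $Y_i$ and changes the sign of $Y_i'$. For $j\neq i$ it preserves $\xi_j$, because it changes the sign of neither factor if $j<i$ and of both if $j>i$. Moreover $|\xi_i|\leq\W(\gamma_{J_i})^2$. So for any function $\psi:\mathbb R\to[-1,1]$, Proposition~\ref{prop:stickbreak} applies to $f=\xi_i\psi(S-\xi_i)$ with $J=J_i$. The indices $j$ with $g\leq2^j\leq n$ satisfy $|j-k|\leq3b+1$, and using~\eqref{eqn:dyadic} we obtain
\begin{equation}\label{eqn:psi}
\big|\la\xi_i\,\psi(S-\xi_i)\ra_n\big|\leq C\sigma\delta_k.
\end{equation}

If $K\leq k+2b+1$, take $n=2^K$ and $\psi\equiv1$. Then~\eqref{eqn:Qdiff}--\eqref{eqn:psi} give $\la Q_{k+1}-Q_k\ra_n\leq CM\sigma\delta_k$, which is the claim.

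If $K>k+2b+1$, take $M=2^{2b}$. We bound $|S|$ in the manner of Stein's method of exchangeable pairs (see e.g.~\cite{Chatterjee}). Let $\lambda=2^b\sigma$ and $\psi(s)=\max\{-1,\min\{1,s/\lambda\}\}$. Since $|s|\leq\lambda+s\psi(s)$ and $\psi$ has Lipschitz constant $1/\lambda$,
\[|S|\leq\lambda+\sum_{i=1}^M\xi_i\psi(S-\xi_i)+\frac1\lambda\sum_{i=1}^M\xi_i^2.\]
Both $\lambda$ and $M\sigma^2/\lambda$ equal $2^{-b}M\sigma$. So~\eqref{eqn:Qdiff}--\eqref{eqn:psi} give
\[\big\la|Q_{k+1}-Q_k|\big\ra_n\leq CM\sigma\delta_k\leq CnL(2^k)\delta_k.\]
Now cut a walk of length $2^K$ into $2^K/n$ segments of length $n$. The quantity $Q_{k+1}-Q_k$ is additive over the segments, so by~\eqref{eqn:cut},
\[\la Q_{k+1}-Q_k\ra_{2^K}\leq\frac{2^K}{n}\,A^2\big\la|Q_{k+1}-Q_k|\big\ra_n\leq C\,2^KL(2^k)\delta_k.\qedhere\]
\end{proof}

\begin{cor}\label{cor:L}
For every $\alpha>0$ we have $L(2^K)\leq K^\alpha$ for all large $K$.
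\end{cor}
\begin{proof}
Let $K\geq k_1$. On $\SAW_{2^K}$ we have $Q_K=\X^2$ and $Q_{k_1}\leq2^{k_1+K}$. Summing Proposition~\ref{prop:scales} over $k$ gives
\[2^{-K}\la\X^2\ra_{2^K}\leq C+C\sum_{k_1\leq k<K}\delta_kL(2^k).\]
This also holds trivially for $K<k_1$. The right-hand side is non-decreasing in $K$, so by~\eqref{eqn:dyadic} it bounds $L(2^K)$ as well, after increasing $C$. The discrete Gronwall inequality then yields
\[L(2^K)\leq C\exp\bigg(C\sum_{k_1\leq k<K}\delta_k\bigg).\]

It remains to show that the sum in the exponent is $o(\log K)$. The terms $2^{-b_k}\leq k^{-2}$ are summable. Each $q_j$ appears in at most $6b_K+3=O(\log K)$ of the $\delta_k$ with $k<K$. Moreover, a fixed $q_j$ appears in only finitely many $\delta_k$ altogether, since $k-3b_k\to\infty$. Thus for every $j_0\geq4$,
\[\limsup_{K\to\infty}\frac1{\log K}\sum_{k_1\leq k<K}\delta_k\leq C\sum_{j>j_0}q_j.\]
By Lemma~\ref{lem:q}, the right-hand side tends to $0$ as $j_0\to\infty$.
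\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $d\geq2$ and $\bub<\infty$, then Corollary~\ref{cor:L} and Proposition~\ref{prop:reduction} show that $d\geq5$. So $\bub=\infty$ for $d=2,3,4$. For $d=1$ we have $G\equiv1$, and for $d\geq5$ the bubble is finite by~\cite{HS}.
\end{proof}

\section*{Appendix}

Here we prove Theorem~\ref{thm:hex}. We work on the honeycomb lattice, where $\x^{-1}=\sqrt{2+\sqrt2}=2\cos(\pi/8)$ by~\cite{DS}, and we no longer assume the bubble condition. A walk which visits $n$ vertices now has weight $\x^n$.

Orient the lattice so that it has vertical edges. The horizontal lines through their mid-edges are called \emph{levels}, and are numbered by the integers. Fix a mid-edge $a$ on level $0$. A \emph{half-plane walk} starts at $a$, ends at a vertex, and has all its vertices above level $0$. A non-empty SAW from $a$ with all its vertices between levels $0$ and $T$ is a \emph{bridge of height $T$} if it ends at a mid-edge on level $T$, and an \emph{arch} if it ends at a mid-edge on level $0$.

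Let $B_T$ and $A_T$ be the total weights of these bridges and arches. A superscript will restrict the number of vertices. Let $h_n$ and $\beta_n$ be the weights of half-plane walks and of bridges of any height with $n$ vertices, and set $\beta_0=1$. The identity of~\cite{DS} gives
\begin{equation}\label{eqn:DS}
\cos(3\pi/8)A_T+B_T\leq1.
\end{equation}
We take the following two estimates from~\cite[Section 2]{OAI}.
\begin{itemize}
\item[$({\rm H}_1)$] There is $c>0$ such that, for all large $T$, the bridges of height $T$ with at least $cT^{4/3}$ vertices have weight at least $cT^{-1/4}$.
\item[$({\rm H}_2)$] There is $C$ such that $\sum_{n\geq0}\beta_n\e^{-un}\leq Cu^{-9/16}$ for all small $u>0$.
\end{itemize}
The first is part of the ``finite bridge estimates'' there. The second appears as $1-\mathbb E\,\e^{-uL}\asymp u^{9/16}$, where $L$ is the length of a random irreducible bridge. By the renewal identity, the sum in $({\rm H}_2)$ is the reciprocal of this quantity.

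The next lemma comes from stopping the argument of~\cite{DS} at a fixed length. The resulting identity is a coefficient form of the off-critical identity of~\cite{EGGL}.

\begin{lem}\label{lem:stopped}
For all $n,T\geq1$ we have $2h_n\geq B_T^{>n}$.
\end{lem}
\begin{proof}
Consider SAWs from $a$ to a mid-edge, with all vertices between levels $0$ and $T$. Give such a walk the complex weight $\x^n\e^{\ii\pi t/8}$, where $n$ is its number of vertices and $t$ is the number of left turns minus the number of right turns. Call it \emph{live} if its last mid-edge leads to an unvisited vertex of the strip. Let $\Phi_n$ be the total complex weight of live walks with $n$ vertices, so that $\Phi_0=1$.

A live walk has two extensions by one vertex, and their complex weights add up to its own because $2\x\cos(\pi/8)=1$. Each extension is live, or is a bridge (with $t=0$), or is an arch (with $t=\pm3$), or leads to a vertex it has already visited. Walks of the last kind are paired by reversing the loop they are about to close. Since $a$ lies outside this loop, the two values of $t$ in a pair differ by $8$, exactly as in~\cite[Lemma 1]{DS}, and the two complex weights cancel. By induction on $n$,
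\[{\rm Re}\,\Phi_n+\cos(3\pi/8)A_T^{\leq n}+B_T^{\leq n}=1.\]
Comparing with~\eqref{eqn:DS} gives ${\rm Re}\,\Phi_n\geq B_T^{>n}$. On the other hand, removing the last half-edge of a live walk leaves a half-plane walk, and at most two live walks give the same one. So $|\Phi_n|\leq2h_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hex}]
Apply Lemma~\ref{lem:stopped} and $({\rm H}_1)$ with $T=\lceil(2n/c)^{3/4}\rceil$. After adjusting the constant to cover small $n$, we find
\begin{equation}\label{eqn:hn}
h_n\geq cn^{-3/16}\qquad\text{for all }n\geq1.
\end{equation}

We now use the renewal decomposition of Kesten~\cite{Kesten}; a similar gluing is used in~\cite{OAI}. Call a half-plane walk \emph{irreducible} if it crosses no positive level exactly once, and let $r_n$ be the weight of those with $n$ vertices. A reducible half-plane walk, cut at the highest level which it crosses exactly once, splits into a bridge and an irreducible walk. Hence
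\[\sum_{m=1}^nh_m\leq\bigg(\sum_{j=0}^n\beta_j\bigg)\bigg(\sum_{m=1}^nr_m\bigg).\]
The left-hand side is at least $cn^{13/16}$ by~\eqref{eqn:hn}. The first factor on the right is at most $Cn^{9/16}$, by $({\rm H}_2)$ with $u=1/n$. Thus $\sum_{m\leq n}r_m\geq cn^{1/4}$.

Take an irreducible walk with $m$ vertices, reflect it in level $0$, and traverse it backwards to $a$. Continue along any half-plane walk with $n+1-m$ vertices. This gives a SAW of $n$ steps. The two pieces can be recovered from any translate of it, by cutting at the lowest level crossed exactly once. There are $2c_n$ SAWs of $n$ steps up to translation, so
\[2c_n\x^{n+1}\geq\sum_{m=1}^nr_m\,h_{n+1-m}\geq cn^{1/4}\,n^{-3/16}=cn^{1/16}.\qedhere\]
\end{proof}

\end{document}
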